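\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gh}{\widehat G}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\m}{\mathfrak m}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\tL}{\widetilde L}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\thbar}{\overline\vartheta}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\DeclareMathOperator{\GL}{GL}
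\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\title{Patching and the Breuil--Schneider conjecture for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct admissible unitary completions of the locally algebraic representations of $\Sp_{2n}(F)$, $\SO_{2n+1}(F)$ and $\GL_N(F)$ attached to generic potentially crystalline parameters of regular weight. Here $F$ is any finite extension of $\Qp$, and $p\nmid 2N$, where $N$ is the dimension of the parameter. There is no restriction on the weight, the inertial type, or the component of the deformation ring.
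\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to construct admissible unitary completions of locally algebraic representations of the split symplectic and odd orthogonal groups over a finite extension $F$ of $\Qp$. Caraiani, Emerton, Gee, Geraghty, Pa\v{s}k\=unas and Shin \cite[Theorem 5.3]{CEG} proved that if $p\nmid 2N$ and $r:G_F\to\GL_N(\Qpbar)$ is generic and potentially crystalline of regular weight, then the representation $\BS(r)$ of $\GL_N(F)$ has such a completion, provided that $r$ lies on an automorphic component of its deformation ring. We extend their theorem to $\Sp_{2n}$ and $\SO_{2n+1}$ under the same condition on $p$. For all three families of groups we make no assumption about components.

\subsection{The Breuil--Schneider conjecture}\label{ss:BS}
Let $G$ be the split group $\Sp_{2n}$ or $\SO_{2n+1}$. Its dual group $\Gh\subset\GL_N$ is $\SO_N$ with $N=2n+1$ in the first case, and $\Sp_N$ with $N=2n$ in the second. Let $\varepsilon$ be the cyclotomic character. By a \emph{parameter} for $G$ we mean a continuous representation $r:G_F\to\GL_N(\Qpbar)$ which preserves the bilinear form defining $\Gh$ up to the multiplier $\varepsilon^{1-N}$, and has determinant $\varepsilon^{N(1-N)/2}$.

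Suppose that $r$ is potentially crystalline of regular weight. Its $\kappa$-Hodge--Tate weights are then $\lambda_{\kappa,i}+N-i$, with $\lambda_{\kappa,1}\ge\dots\ge\lambda_{\kappa,N}$ and $\lambda_{\kappa,i}=-\lambda_{\kappa,N+1-i}$. Let $\pi_\alg(r)$ be the irreducible algebraic representation of $\operatorname{Res}_{F/\Qp}G$ with highest weight $(\lambda_{\kappa,1},\dots,\lambda_{\kappa,n})_\kappa$. It is self-dual.

The semisimple representation $\phi_r:=\mathrm{WD}(r)^{F\text{-ss}}\otimes|\cdot|^{(N-1)/2}$ of $W_F$ is also self-dual, so we may write
\begin{equation}\label{eq:decomp}
\phi_r=\phi_0\oplus\bigoplus_{i=1}^k(\phi_i\oplus\phi_i^\vee),
\end{equation}
where $\phi_1,\dots,\phi_k$ are irreducible, and $\phi_0$ is the sum of the self-dual irreducible representations occurring with odd multiplicity. Then $\phi_0$ is a discrete parameter, without monodromy, for a group $G_0$ of the same type as $G$. Its $L$-packet \cite{Art} consists of supercuspidal representations, by a theorem of M{\oe}glin (see \cite{Xu}). Choose any member $\tau_0$, put $\pi_i=\rec^{-1}(\phi_i)$, and set
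\[
\pi_\sm(r):=\pi_1\times\dots\times\pi_k\rtimes\tau_0,\qquad \BS(r):=\pi_\sm(r)\otimes\pi_\alg(r),
\]
where the parabolic induction is normalised. Our results hold for all choices of $\tau_0$ and of the $\phi_i$.

For $G=\GL_N$ a parameter is any $N$-dimensional representation, and $\pi_\sm(r)$ is induced from the supercuspidal representations attached to the constituents of $\phi_r$. It is irreducible exactly when $r$ is generic in the sense of \cite{CEG}, and $\BS(r)$ is then as defined there.

\begin{ithm}\label{thmA}
Let $G$ be $\GL_N$, $\Sp_{2n}$ or $\SO_{2n+1}$, and suppose that $p\nmid 2N$. Let $r$ be a potentially crystalline parameter for $G$ of regular weight, such that $\pi_\sm(r)$ is irreducible. Then $\BS(r)$ admits a nonzero unitary admissible Banach completion.
\end{ithm}

We deduce this from Theorem~\ref{thm:main}, which has no irreducibility hypothesis. For crystalline parameters that theorem gives the nonvanishing predicted for split groups in \cite{ST} and \cite[\S\S5--6]{BS}, together with admissibility. Put $K=G(\cO_F)$, and let $\mathcal H$ be the spherical Hecke algebra.

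\begin{ithm}\label{thmB}
Let $G$ be $\Sp_{2n}$ or $\SO_{2n+1}$, and suppose that $p\nmid 2N$. Let $r$ be any crystalline parameter of regular weight, and let $\chi_r$ be the character of $\mathcal H$ with Satake parameter $\phi_r$. Then
$\bigl(\cInd_K^{G(F)}\mathbf 1\otimes_{\mathcal H,\chi_r}\Qpbar\bigr)\otimes\pi_\alg(r)$
admits a nonzero unitary admissible Banach completion.
\end{ithm}

We do not reach the conjecture for all split groups. The even orthogonal and exceptional groups, the primes dividing $2N$, and parameters with nonzero monodromy are not treated.

\subsection{Earlier work}
For $\GL_N$, Pyvovarov extended the theorem of \cite{CEG} to generic potentially semistable representations on automorphic components, and studied the non-generic potentially crystalline case \cite{Pyv1,Pyv2}. For other groups, the closest results that we know are those of Sorensen \cite{Sor}, for essentially discrete series, and of Gro{\ss}e-Kl\"onne \cite{GrK}, who constructs invariant norms on spherical representations for $F=\Qp$ and small weights.

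It was shown in \cite[Corollary 5.4]{CEG} that potentially diagonalisable representations lie on automorphic components. Potential diagonalisability was known for ordinary representations \cite{BLGGT}, in the Fontaine--Laffaille range \cite{GL}, for two-dimensional potentially Barsotti--Tate representations \cite{GK}, and in dimension three and minimal regular weight \cite{BLL}. We need it in general, and we prove in Appendix~\ref{app} that it holds for every potentially crystalline representation when $p$ is odd. This disposes of the case $G=\GL_N$ of Theorem~\ref{thmA}. The body of the paper concerns the other two families.

\subsection{The patching construction}
Unlike the module of \cite{CEG}, our patched representation is not given an action of a deformation ring, and we never attach Galois representations to automorphic forms on $G$. We patch the Galois side and the automorphic side separately, and compare them through the diamond operators.

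On the Galois side, limits of characteristic zero points of Taylor--Wiles level turn out to be Zariski dense in the patched deformation ring $R_\infty$. Each of these points is automorphic for $\GL_N$, and so descends to a definite form of $G$. On the automorphic side, a Hecke operator at $p$ has a characteristic polynomial of bounded degree over the ring of diamond operators. The eigenvalue predicted by local Langlands is a root of this polynomial at every automorphic point. By density it is a root at every point of $R_\infty$, and in particular at $r$.

Transferring eigenvalues by characteristic polynomials and density is modelled on Chenevier's argument for eigenvarieties \cite{Che}. The globalisation follows \cite{Cal} and \cite[Appendix A]{EG}, and the construction of lifts is that of Khare--Wintenberger \cite{KW}. The treatment of Iwahori level follows \cite{BHKT}, and the use of ultraproducts is due to Scholze \cite{Sch}. For descent we use the classification of Arthur and Ta\"ibi \cite{Art,Tai}. As with other applications of \cite{Art}, this relies on the twisted weighted fundamental lemma; see \cite{AGIKMS} for its status.

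\subsection{Outline of the paper}
Section~\ref{sec:patch} contains the two patching constructions. In Section~\ref{sec:hecke} we relate the Bernstein centre of $G$ to local deformation rings. We compare the two constructions in Section~\ref{sec:lg}, and deduce the main theorems in Section~\ref{sec:BS}. Appendix~\ref{app} is independent of the rest.

\subsection{Notation}
We normalise $\Art$, $\rec$ and Hodge--Tate weights as in \cite[\S1.8]{CEG}. Thus $\Frob$ is a geometric Frobenius, and $\varepsilon$ has weight $-1$. We fix an isomorphism $\Qpbar\cong\mathbb C$. The coefficient field $E/\Qp$ is finite, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F$. We enlarge it so that the finitely many objects under discussion are defined over it. A completion of a representation is an equivariant map, with dense image, from such an $E$-model to an $E$-Banach space representation.

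In Sections~\ref{sec:patch}--\ref{sec:BS}, $G$ is $\Sp_{2n}$ or $\SO_{2n+1}$, and $p\nmid 2N$. Bilinear forms are antidiagonal, $T\cong\mathbb G_m^n$ is the diagonal torus of $G$, and $K_1$ is the first congruence subgroup of $K$. The flag variety of $G$ has dimension $n^2$. Put $\gh=\operatorname{Lie}\Gh$ and $\cG=\mathbb G_m\cdot\Gh$. Let $\nu:\cG\to\cG/\Gh\cong\mathbb G_m$ be the multiplier if $N$ is even, and the scalar factor if $N$ is odd. Put $\omega=\varepsilon^{1-N}$ or $\omega=\varepsilon^{(1-N)/2}$ accordingly. A \emph{$\cG$-representation} is a continuous homomorphism $\rho$ from a Galois group to $\cG$ with $\nu\circ\rho=\omega$. All lifts and deformations of $\cG$-representations are required to satisfy this condition.

\section{The patching argument}\label{sec:patch}

Fix a potentially crystalline parameter $r$ of regular weight. After conjugating it and enlarging $E$, we may assume that it takes values in $\cG(\cO)$ \cite[Theorem 4.8]{BHKT}.

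\subsection{Globalisation}
We begin with the finite group that will be the global residual image. The cohomology computation follows the method of \cite{CPS}.

\begin{lem}\label{lem:big}
There is a finite field $\F_0$, over which $\overline r$ is defined, such that $\Gamma=\Gh(\F_0)$ has the following properties. It acts absolutely irreducibly on $\gh$; it contains a diagonal element $\overline t$ with distinct entries; its semisimple elements span $\mathfrak{gl}_N$; and $H^1(\Gamma,\mathfrak{gl}_N(\F_0))=0$.
\end{lem}

\begin{proof}
Since $p$ is odd, $\gh$ and the standard representation are irreducible for the algebraic group $\Gh$, and semisimple elements are dense in $\Gh$. So the first three properties hold once $\F_0$ contains a large enough field.

Put $M=\mathfrak{gl}_N(\F_0)$. Let $H$ and $U$ be the diagonal and the upper unitriangular subgroups of $\Gamma$. The weights of $M$ have coordinates in $[-2,2]$, and $p\ge3$. So for $\F_0$ large they are distinct on $H$, and a weight agrees on $H$ with $p^i\alpha$, for a simple root $\alpha$ and $0\le i<[\F_0:\F_p]$, only if it equals $\alpha$ and $i=0$.

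Restriction embeds $H^1(\Gamma,M)$ in $H^1(U,M)^H$. The $H$-invariant coboundaries have dimension $\dim M^H-\dim M^{HU}=N-1$. An $H$-invariant cocycle is determined by its restrictions to the simple root groups $U_\alpha$, which generate $U$. Filtering $M$ by an $HU$-stable flag gives
\[
\dim Z^1(U_\alpha,M)^H\le\sum_\lambda\dim M_\lambda\cdot\dim\Hom_H(U_\alpha,\lambda)=\dim M_\alpha .
\]
The spaces $M_\alpha$ together make up the superdiagonal, of dimension $N-1$. So every $H$-invariant cocycle is a coboundary.
\end{proof}

As $p\nmid 2N$, both $\gh$ and the scalars are direct summands of $\mathfrak{gl}_N$. Hence $H^1(\Gamma,\gh)=0$, and $\Gamma$ has no quotient of order $p$. Now let $D\subset\GL_b(\F)$, with $b\le2$, be absolutely irreducible of order prime to $p$. Then $H^1(\Gamma\times D,\mathfrak{gl}_{bN})=0$, and the semisimple elements of $\Gamma\times D$ span $\mathfrak{gl}_{bN}$. So the image of $\Gamma\times D$ in $\GL_{bN}(\F)$ is adequate in the sense of \cite[Definition 2.3]{Tho}; see the appendix to that paper.

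\begin{prop}\label{prop:glob}
There are a totally real field $L$ of even degree, a $\cG$-representation $\rhobar:G_L\to\cG(\F_0)$, a representation $\vartheta:G_\Q\to\GL_b(\cO)$, and a soluble Galois imaginary CM extension $\tL/L$, with the following properties.
\begin{enumerate}
\item The set $S$ of $p$-adic places of $L$ has at least two elements. Each $\rhobar|_{G_{L_w}}$, $w\in S$, has a potentially crystalline lift $r_w$ of regular weight. For some $v\in S$ we have $L_v\cong F$ and $r_v=r$.
\item $\rhobar$ is unramified outside $S$, $\rhobar(G_{L(\zeta_p)})=\Gamma$, and $\dim\gh^{\,c}=n^2$ for each complex conjugation $c$.
\item If $N$ is even then $\vartheta$ is the trivial character. If $N$ is odd then $\vartheta$ is induced from an algebraic character of an imaginary quadratic field, and $\det\vartheta=\varepsilon^{-N}$. In both cases each $r_w\otimes\vartheta$ has regular weight, and $\vartheta|_{G_{\tL}}$ is unramified outside $p$.
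\item $\zeta_p\notin\tL$, the $p$-adic places of $\tL^+$ split in $\tL$, and $(\rhobar\otimes\thbar)(G_{\tL(\zeta_p)})$ is adequate. Moreover $(\rhobar\otimes\thbar)|_{G_{\tL}}$ has a potentially crystalline lift attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a totally real field $L_0$ of even degree with at least two $p$-adic places, one of which, $v_0$, has completion $F$. Put $r_0=\diag(1,\varepsilon^{-1},\dots,\varepsilon^{1-N})$, which is a $\cG$-representation.

If $N$ is odd, take a newform with trivial character and with complex multiplication by a field not contained in $L_0(\zeta_p)$. Let $\vartheta$ be the Tate twist of its Galois representation with determinant $\varepsilon^{-N}$. We choose the (even) weight so large that $r\otimes\vartheta$ and $r_0\otimes\vartheta$ have regular weight. After twisting the inducing character by a ring class character of large prime order, $\thbar|_{G_{L_0(\zeta_p)}}$ is absolutely irreducible. Its image $D$ has order prime to $p$. If $N$ is even, put $D=1$.

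We apply \cite[Proposition 3.2]{Cal}, which realises any finite group over a finite extension of $L_0$, split at finitely many given places, with prescribed local behaviour there and prescribed linear disjointness. We obtain a totally real extension of $L_0$, split at $v_0$, and a surjection $\rhobar$ from its Galois group onto $\cG(\F_0)$. We can require that $\rhobar$ is conjugate to $\overline r$ above $v_0$, that $\nu(\rhobar(c))=\overline\omega(c)$ and $\dim\gh^{\,c}=n^2$ for each complex conjugation $c$, and that the field cut out by $\rhobar$ is linearly disjoint over $L_0$ from the field cut out by $\thbar$ and $\overline\varepsilon$. Let $L_1$ be the field cut out by $(\nu\circ\rhobar)\overline\omega^{-1}$. It is totally real and split at $v_0$. On $G_{L_1}$, $\rhobar$ is a $\cG$-representation, and $(\rhobar,\thbar)$ maps $G_{L_1(\zeta_p)}$ onto $\Gamma\times D$. We choose all further extensions, and their composita, so as to preserve the image of $(\rhobar,\thbar,\overline\varepsilon)$.

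The representation $\rhobar\otimes\thbar$ is symplectic with multiplier $\overline\varepsilon^{1-bN}$. By \cite[Theorem 3.1.2]{BLGGT}, which applies to any such representation for odd $p$, it is ordinarily automorphic over a totally real Galois extension $L_2/L_1$. Let $L_3\subset L_2$ be the decomposition field of a place above $v_0$. Then $L_2/L_3$ is soluble, and $L_3$ has a place $v_3$ with completion $F$.

By \cite[Lemma 4.1.2]{CHT} there is a soluble totally real Galois extension $L/L_3$, split at $v_3$, over which $\rhobar$ is unramified outside $p$, and $\rhobar$ and $\overline\varepsilon$ are trivial at the $p$-adic places not above $v_3$. At those places put $r_w=r_0$. Above $v_3$ let $r_w$ be a conjugate of $r$; after conjugating $\rhobar$, one of them is $r$ itself.

Finally let $\tL$ be the compositum of $LL_2$ with a soluble Galois CM extension of $L$. We choose the latter to contain an imaginary quadratic field in which $p$ splits, to kill the ramification of $\vartheta$ outside $p$, and so that the ordinary automorphic representation over $\tL$ descends to a definite unitary group. Hida theory \cite{Ger} replaces that representation by a congruent ordinary one whose consecutive Hodge--Tate weights differ by at least $2$. Such an ordinary representation is potentially crystalline.
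\end{proof}

\subsection{Galois deformations}
For $w\in S$, consider the ring parameterising potentially crystalline lifts of $\rhobar|_{G_{L_w}}$ with the Hodge type and inertial type of $r_w$. It is reduced, $\cO$-flat and equidimensional of dimension $1+\dim\Gh+n^2[L_w:\Qp]$, and its generic fibre is regular \cite[\S3.3]{BG}. Let $R_w$ be its irreducible component through $r_w$. Having an $E$-point, $R_w[1/p]$ is geometrically irreducible. Therefore $R^{\mathrm{loc}}:=\widehat\bigotimes_{w\in S}R_w$ is a domain \cite[Lemma 3.3]{BLGHT}, of dimension $1+\#S\dim\Gh+n^2[L:\Q]$.

A \emph{Taylor--Wiles set} is a finite set $Q$ of finite places $u\notin S$ such that $\mathbf Nu\equiv1\bmod p$ and $\rhobar(\Frob_u)$ is $\Gamma$-conjugate to $\overline t$. Let $R_Q$ be the universal ring for deformations of $\rhobar$ which are unramified outside $S\cup Q$ and factor through $R_w$ at each $w\in S$. Let $R_Q^\square$ be its version with framings at $S$. This is an $R^{\mathrm{loc}}$-algebra, and a power series ring over $R_Q$ in $\#S\dim\Gh$ variables.

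For $u\in Q$, every lift of $\rhobar|_{G_{L_u}}$ is a sum of tamely ramified characters. These are determined by the characters $\psi_{u,1},\dots,\psi_{u,n}$ lifting the first $n$ entries of $\overline t$. Let $\Delta_u$ be the maximal $p$-quotient of $T(\cO_{L_u})$. The map $(x_i)\mapsto\prod_i\psi_{u,i}(\Art x_i)$ makes the local lifting ring formally smooth over $\cO[\Delta_u]$, of relative dimension $\dim\Gh$. Put $\Delta_Q=\prod_{u\in Q}\Delta_u$. Then $R_Q$ is an $\cO[\Delta_Q]$-algebra, and its quotient by the augmentation ideal is $R_\emptyset$.

We use the following combination of \cite[Theorem A.4.1]{BLGG} with Thorne's automorphy lifting and finiteness theorems \cite{Tho}, \cite[Theorems 2.3.1, 2.3.2]{BLGGT}.

\begin{thm}\label{thm:alt}
Let $\tL$ be an imaginary CM field with $\zeta_p\notin\tL$, in which the $p$-adic places of $\tL^+$ split. Let $\overline s:G_{\tL}\to\GL_d(\F)$ be such that $\overline s(G_{\tL(\zeta_p)})$ is adequate. Suppose that $\overline s$ has a potentially diagonalisable lift attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation. At one place above each $p$-adic place of $\tL^+$, fix a potentially diagonalisable component of a potentially crystalline lifting ring of regular weight. Then the universal ring for polarised deformations of multiplier $\varepsilon^{1-d}$, unramified outside $p$ and lying on these components, is finite over $\cO$. All its $\Qpbar$-points are automorphic.
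\end{thm}

\begin{prop}\label{prop:aut}
Let $Q$ be a Taylor--Wiles set.
\begin{enumerate}
\item $R_\emptyset$ is finite over $\cO$.
\item Every $\Qpbar$-point of $R_Q$ is attached to a regular algebraic, self-dual, cuspidal automorphic representation of $\GL_N(\A_L)$ with trivial central character.
\item Every character $\zeta:\Delta_Q\to\Qpbar^\times$ extends to a point of $R_Q$, defined over an extension of $E(\zeta)$ of degree at most $\dim_\F R_\emptyset/\varpi$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:PD} and Proposition~\ref{prop:glob}, Theorem~\ref{thm:alt} applies to $\rhobar\otimes\thbar$ over $\tL$, with any choice of components. As $R_w$ is a domain, tensoring with $\vartheta$ and restricting to a completion of $\tL$ maps $\operatorname{Spec}R_w$ into a single component.

(1) By the finiteness in Theorem~\ref{thm:alt}, the universal deformation over $R_\emptyset/\varpi$ has finite image. So modulo any prime containing $\varpi$ its traces are algebraic over $\F$. Since $\gh$ is a direct summand of $\mathfrak{gl}_N$, the ring $R_\emptyset$ is a quotient of the deformation ring of the absolutely irreducible $\GL_N$-valued representation $\rhobar$. It is therefore topologically generated by traces. Hence $R_\emptyset/\varpi$ has dimension zero.

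(2) Let $\rho$ be a point of $R_Q$. Inertia at $Q$ acts through a finite group. So after enlarging $\tL$, keeping the properties in Proposition~\ref{prop:glob}, the representation $(\rho\otimes\vartheta)|_{G_{\tL}}$ is unramified outside $p$. It is then automorphic by Theorem~\ref{thm:alt}. If $N$ is odd, it is induced from a twist of the restriction of $\rho$ to a quadratic extension of $\tL$, and this restriction is automorphic by \cite[Lemma 2.2.4]{BLGGT}. In both cases $\rho$ is irreducible and automorphic over a soluble Galois CM extension of $L$, so it is automorphic \cite[Lemma 2.2.2]{BLGGT}. Self-duality and the triviality of the central character follow from the multiplier and determinant of $\rho$.

(3) We have $H^0(G_L,\gh)=H^0(G_L,\gh(1))=0$. So the deformation ring framed at $S\cup Q$ has a presentation over the completed tensor product of the local lifting rings, in which the number of relations exceeds the number of variables by at most $\sum_{w\mid\infty}\dim\gh^{\,c_w}=n^2[L:\Q]$; see \cite[\S4.2]{BG}. Imposing the conditions $R_w$ and $\zeta$ gives a local ring of dimension $1+\#(S\cup Q)\dim\Gh+n^2[L:\Q]$. Removing the framings, we find that $R_Q\otimes_{\cO[\Delta_Q],\zeta}\cO_{E(\zeta)}$ has dimension at least $1$. By (1) and Nakayama's lemma, it is generated as an $\cO_{E(\zeta)}$-module by $\dim_\F R_\emptyset/\varpi$ elements. The claim follows.
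\end{proof}

\subsection{Auxiliary primes}
Let $G_{L,S}$ be the Galois group of the maximal extension of $L$ unramified outside $S$ and $\infty$. Put $q=\dim H^1(G_{L,S},\gh(1))$ and $g=nq-n^2[L:\Q]$.

\begin{lem}\label{lem:TW}
For each $m\ge1$ there is a Taylor--Wiles set $Q_m$ of $q$ places, each with $\mathbf Nu\equiv1\bmod p^m$, such that $R_{Q_m}^\square$ is topologically generated over $R^{\mathrm{loc}}$ by $g$ elements.
\end{lem}

\begin{proof}
Let $L(m)$ be the field cut out by $\rhobar$ over $L(\zeta_{p^m})$. As $\Gamma$ has no quotient of order $p$, the Galois group of $L(m)/L(\zeta_{p^m})$ is $\Gamma$. Since $H^0(\Gamma,\gh)=H^1(\Gamma,\gh)=0$, a nonzero class $[x]\in H^1(G_{L,S},\gh(1))$ has nonzero restriction to $G_{L(m)}$. By irreducibility, $x(G_{L(m)})$ spans $\gh$.

Choose $\gamma\in G_{L(\zeta_{p^m})}$ with $\rhobar(\gamma)=\overline t$. After multiplying $\gamma$ by an element of $G_{L(m)}$, the value $x(\gamma)$ lies outside the proper subspace $(\gamma-1)\gh$. By the Chebotarev density theorem we can therefore choose $Q_m$ such that $H^1(G_{L,S},\gh(1))$ injects into $\bigoplus_{u\in Q_m}H^1(G_{L_u},\gh(1))$.

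The relative tangent space of $R_{Q_m}^\square$ has dimension $h^1_{\mathcal L}+\sum_{w\in S}h^0(G_{L_w},\gh)$, where the Selmer condition $\mathcal L$ is zero at $S$ and unrestricted at $Q_m$. The module $\gh$ is self-dual, and we have just killed the dual Selmer group. Each $u\in Q_m$ contributes $h^1-h^0=h^0(G_{L_u},\gh(1))=n$ to the Greenberg--Wiles formula, and each infinite place contributes $-n^2$. So the dimension is $g$.
\end{proof}

\subsection{Patching}\label{ss:patch}
Put
\[
R_\infty=R^{\mathrm{loc}}[[x_1,\dots,x_g]],\qquad \Lambda=\cO[[\Z_p^{nq}]],\qquad \Lambda^\square=\Lambda[[y_1,\dots,y_{\#S\dim\Gh}]].
\]
The domains $R_\infty$ and $\Lambda^\square$ have the same dimension. Write $\Delta_m=\Delta_{Q_m}$. This is a product of $nq$ cyclic groups of order at least $p^m$, and a choice of generators gives a surjection $\Lambda\to\cO[\Delta_m]$. Together with the framing variables it gives a map $\Lambda^\square\to R_{Q_m}^\square$. Choose a surjection of $R^{\mathrm{loc}}$-algebras $R_\infty\to R^\square_{Q_m}$, with kernel $I_m$, and a lift $j_m:\Lambda^\square\to R_\infty$.

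Fix a nonprincipal ultrafilter $\cU$ on the integers $m\ge1$. All limits over $m$ are taken along $\cU$. By compactness, the $j_m$ converge to a local homomorphism $j:\Lambda^\square\to R_\infty$. Call $z:R_\infty\to\Qpbar$ a \emph{limit point} if $z=\lim z_m$, where each $z_m$ factors through $R^\square_{Q_m}$, and all the $z_m$ take values in a fixed finite extension of $E$.

\begin{prop}\label{prop:dense}
The limit points are Zariski dense in $\operatorname{Spec}R_\infty$.
\end{prop}

\begin{proof}
Let $J$ be the intersection of their kernels. We show that $\Lambda^\square\to R_\infty/J$ is injective and finite. Then $\dim R_\infty/J=\dim R_\infty$, so $J=0$.

Let $\xi$ be a point of $\Lambda^\square$ given by a finite order character of $\Z_p^{nq}$ and by values of the $y_i$ in $\varpi\cO$. For large $m$ the character factors through $\Delta_m$. By Proposition~\ref{prop:aut}(3), $\xi$ then extends to a point $z_m$ of $R^\square_{Q_m}$ whose degree over $E$ is bounded independently of $m$. There are only finitely many extensions of bounded degree, so $z=\lim z_m$ is a limit point, and $z\circ j=\xi$. These points $\xi$ are Zariski dense in $\operatorname{Spec}\Lambda^\square$, which proves injectivity.

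Let $a_1,\dots,a_l$ generate the maximal ideal of $\Lambda^\square$. The quotient of $R^\square_{Q_m}$ by the $a_i$ is the Artinian ring $R_\emptyset/\varpi$. So there is an integer $c$ such that each $x\in\m_{R_\infty}^c$ can be written, for every $m$, as
\[
x=\sum_ij_m(a_i)b_{i,m}+b_m,\qquad b_{i,m}\in R_\infty,\quad b_m\in I_m .
\]
Every limit point kills $\lim b_m$. Passing to the limit gives $\m_{R_\infty}^c\subset(j(a_1),\dots,j(a_l))+J$, which proves finiteness.
\end{proof}

Let $y:R_\infty\to\cO$ be the point given by the $r_w$ and by $x_i\mapsto0$. Let $s:\Lambda\to\cO$ be the restriction of $y\circ j$.

\subsection{Definite groups}\label{ss:definite}
As $[L:\Q]$ is even, $G$ has an inner form $\mathbf G$ over $L$ which is compact at all infinite places and split at all finite places. We identify $\mathbf G(L_w)$ with $G(L_w)$ for finite $w$.

For $w\in S\setminus\{v\}$, choose a torsion-free open subgroup $U_w\subset G(\cO_{L_w})$ with $\pi_\sm(r_w)^{U_w}\ne0$. Let $W$ be a stable $\cO$-lattice in $\bigotimes_{w\in S\setminus\{v\}}\pi_\alg(r_w)$. For $u\in Q_m$, let $U_u$ be the kernel of the map from the standard Iwahori subgroup to $\Delta_u$. At the remaining finite places $w\neq v$, let $U_w=G(\cO_{L_w})$. Write $U^v(m)$ for the product of these groups. Let $\mathcal A_m$ be the space of locally constant functions
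\[
\mathsf f:\mathbf G(L)\backslash\mathbf G(\A_L^\infty)\to W\otimes E/\cO,\qquad \mathsf f(xk)=k_p^{-1}\mathsf f(x)\quad\text{for }k\in U^v(m).
\]
It is a smooth representation of $G(F)\times\Delta_m$. The arithmetic stabilisers are finite and embed in a torsion-free group $U_w$, so they are trivial. Hence, as a representation of $K\times\Delta_m$, the space $\mathcal A_m$ is a finite sum of copies of $C^\infty(K\times\Delta_m,E/\cO)$.

For $u\in Q_m$ and dominant $\lambda\in X_*(T)$, the operators $[U_u\lambda(\varpi_u)U_u]$ commute with each other and with $G(F)\times\Delta_m$. Regard $\lambda$ as a character of the diagonal torus of $\Gh$. Let $\mathcal A_m'$ be the direct summand of $\mathcal A_m$ on which each of these operators has generalised residual eigenvalue $\lambda(\overline t)$. Its Pontrjagin dual $M_m$ is finite projective over $\cO[\Delta_m][[K]]$, where we let $\Delta_m$ act by transposition. In particular it is free over the local ring $\cO[\Delta_m][[K_1]]$.

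\begin{lem}\label{lem:rank}
The rank of $M_m$ over $\cO[\Delta_m][[K_1]]$ is bounded independently of $m$.
\end{lem}

\begin{proof}
The rank is the dimension of the generalised $\overline t$-eigenspace $X'$ in the space $X=\mathcal A_m[\varpi]^{K_1\times\Delta_m}$ of forms with Iwahori level at $Q_m$. Since $\mathbf Nu=1$ in $\F$, the Iwahori--Hecke algebra at $u$ is the group algebra $\F[X_*(T)\rtimes W_G]$, where $W_G$ is the Weyl group. The trace from Iwahori level to hyperspecial level at all $u\in Q_m$ is the sum of the elements of $W_G^{Q_m}$.

The element $\overline t$ has trivial stabiliser in $W_G$. So the translates of $X'$ under $W_G^{Q_m}$ are distinct generalised eigenspaces, and the trace is injective on $X'$. Its target is a finite-dimensional space independent of $m$.
\end{proof}

\subsection{Admissible unitary Banach representations}\label{ss:banach}
Fix $a\ge1$. For large $m$ the map $s\bmod\varpi^a$ factors through $\cO[\Delta_m]$, and we put
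\[
\Theta_{m,a}=\bigl(M_m\otimes_{\cO[\Delta_m],s}\cO/\varpi^a\bigr)^\vee\subset\mathcal A_m'.
\]
This is a smooth representation of $G(F)$. Let $\Theta_a$ be the space of smooth vectors in the ultraproduct $\prod_\cU\Theta_{m,a}$. An open subgroup $K'$ of $K$ is topologically finitely generated, so $\Theta_a^{K'}=\prod_\cU\Theta_{m,a}^{K'}$.

By Lemma~\ref{lem:rank}, the rank of $M_m$ takes a constant value $d$ along $\cU$. Hence $\Theta_a|_{K_1}\cong C^\infty(K_1,\cO/\varpi^a)^d$, compatibly with the maps $\varpi:\Theta_{a+1}\to\Theta_a$. Put
\[
V^\circ=\varprojlim_a\Theta_a,\qquad V=V^\circ[1/p].
\]
The lattice $V^\circ$ is stable under $G(F)$, and $V|_{K_1}\cong C(K_1,E)^d$. So $V$ is an admissible unitary Banach representation of $G(F)$.

\section{Hecke algebras and types}\label{sec:hecke}

\subsection{The Bernstein centre}
Let $\Omega$ be the component of the Bernstein variety of $G(F)$ containing the cuspidal support of $\pi_\sm(r)$. Its points are represented by tuples $(\pi_1\chi_1,\dots,\pi_k\chi_k;\tau_0)$, with the $\chi_i$ unramified. Let $\Omega'$ be the component for $\GL_N(F)$ whose points are the semisimple representations of $W_F$ agreeing with $\phi_r$ on inertia, and let $\fZ'$ be its ring of functions over $E$. The assignment
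\[
(\pi_i\chi_i;\tau_0)\longmapsto\phi_0\oplus\bigoplus_i\bigl(\phi_i\chi_i\oplus(\phi_i\chi_i)^\vee\bigr)
\]
defines a morphism $\iota:\Omega\to\Omega'$. It is injective on points. Indeed, the right hand side determines the $\pi_i\chi_i$ up to permutations and contragredients, and these operations are realised by Weyl group elements which fix $\tau_0$.

We regard $f\in\fZ'$ as the element of the Bernstein centre of $G(F)$ which is $f\circ\iota$ on $\Omega$ and zero on the other components.

For a $\Qpbar$-point $z$ of $R_v$, let $\phi_z$ be the associated representation of $W_F$, normalised as in \S\ref{ss:BS}. By \cite[Theorem 4.1]{CEG}, applied to the underlying $\GL_N$-valued family, there is a homomorphism
\[
\eta:\fZ'\to R_v[1/p]\quad\text{with}\quad z(\eta(f))=f(\phi_z)\ \text{ for all }f\text{ and }z .
\]

\begin{lem}\label{lem:packet}
For each $\Qpbar$-point $z$ of $R_v$ we have $\phi_z\in\iota(\Omega)$. Suppose moreover that $\phi_z$ is bounded, and that $\sigma$ is an irreducible representation of $K$ occurring in $\pi_\sm(r)$. Then the $L$-packet of $\phi_z$ has a member which contains $\sigma$, and on which each $f\in\fZ'$ acts by $f(\phi_z)$.
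\end{lem}

\begin{proof}
Let $\phi$ be an irreducible self-dual representation of $W_F$. Its multiplicity $e(z)$ in $\phi_z$ is the multiplicity of the eigenvalue $1$ of $\Frob$ on $(\phi\otimes\phi_z)^{I_F}$. This space is self-dual, so
\[
(-1)^{e(z)}=\det\bigl(-\Frob\mid(\phi\otimes\phi_z)^{I_F}\bigr).
\]
The right hand side is the value at $\phi_z$ of a regular function on $\Omega'$. Since $R_v[1/p]$ is geometrically connected, the existence of $\eta$ shows that it is independent of $z$.

So in the decomposition \eqref{eq:decomp} of $\phi_z$, the first summand is again $\phi_0$. The complementary summands of $\phi_z$ and $\phi_r$ agree on inertia, so their irreducible constituents agree up to unramified twist. Therefore $\phi_z=\iota(\pi_i\chi_i;\tau_0)$ for some $\chi_i$.

If $\phi_z$ is bounded, then all irreducible summands of $\pi_1\chi_1\times\dots\times\pi_k\chi_k\rtimes\tau_0$ belong to its $L$-packet, by the construction of tempered packets \cite[\S2.4]{Art}. This induced representation has the same restriction to $K$ as $\pi_\sm(r)$. So one of its summands contains $\sigma$.
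\end{proof}

The lemma applies equally at each $w\in S\setminus\{v\}$. It shows there that the packet of any bounded parameter arising from $R_w$ has a member with nonzero $U_w$-invariants.

\section{Local-global compatibility}\label{sec:lg}

We use the following case of the multiplicity formula \cite[Theorem 1.5.2]{Art}, \cite[Theorem 4.0.1]{Tai}.

\begin{thm}\label{thm:arthur}
Let $\Pi$ be a regular algebraic, self-dual, cuspidal automorphic representation of $\GL_N(\A_L)$ with trivial central character. Let $\pi_\infty$ be the irreducible representation of $\mathbf G(L\otimes\mathbb R)$ whose infinitesimal character transfers to that of $\Pi_\infty$. For each finite place $w$ let $\pi_w$ be any member of the $L$-packet of $\rec(\Pi_w)$, spherical for almost all $w$. Then $\pi_\infty\otimes\bigotimes_w'\pi_w$ is an automorphic representation of $\mathbf G$.
\end{thm}

To see that the formula gives this, note that $\Pi$ is orthogonal if $N$ is odd. If $N$ is even, its archimedean parameters are symplectic and not orthogonal, so $\Pi$ is symplectic. Thus $\Pi$ is a simple generic global parameter for $G$. Its component group is trivial, so there is no sign condition.

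Fix an irreducible representation $\sigma$ of $K$ occurring in $\pi_\sm(r)$. Each $f\in\fZ'$ gives an endomorphism of
\[
\cInd_K^{G(F)}(\sigma\otimes\pi_\alg(r))=(\cInd_K^{G(F)}\sigma)\otimes\pi_\alg(r),
\]
and so acts on $\Hom_K(\sigma\otimes\pi_\alg(r),V)$.

\begin{thm}\label{thm:lg}
For every $f\in\fZ'$, the number $f(\phi_r)$ is an eigenvalue of $f$ on the finite-dimensional space $\Hom_K(\sigma\otimes\pi_\alg(r),V)$.
\end{thm}

\begin{proof}
Let $\sigma^\circ$ be a $K$-stable lattice in $\sigma\otimes\pi_\alg(r)$. After multiplying $f$ by a power of $p$, we may assume that it preserves $\cInd_K^{G(F)}\sigma^\circ$ and that $\eta(f)\in R_v$.

The module $M_m(\sigma^\circ):=\Hom_K(\sigma^\circ,\mathcal A'_m)^\vee$ is free over $\cO[\Delta_m]$, and its rank is bounded by Lemma~\ref{lem:rank}. Let $P_m\in\Lambda[X]$ be a monic lift of the characteristic polynomial of $f$ on this module. The $P_m$ converge along $\cU$ to a monic polynomial $P\in\Lambda[X]$.

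Now $\Hom_K(\sigma^\circ,\Theta_{m,a})$ is dual to $M_m(\sigma^\circ)\otimes_s\cO/\varpi^a$. Since an open subgroup of $K$ acts trivially on $\sigma^\circ/\varpi^a$, the ultraproduct of these modules is $\Hom_K(\sigma^\circ,\Theta_a)$, compatibly with $f$. Letting $a$ grow, we find that $\Hom_K(\sigma^\circ,V^\circ)$ is finite free over $\cO$, and that $f$ has characteristic polynomial $s(P)$ on it.

We claim that
\begin{equation}\label{eq:root}
j(P)\bigl(\eta(f)\bigr)=0\quad\text{in }R_\infty .
\end{equation}
Applying $y$ to \eqref{eq:root} gives $s(P)(f(\phi_r))=0$, which is the theorem. By Proposition~\ref{prop:dense} and continuity, to prove the claim it suffices to show that $j_m(P_m)(\eta(f))$ vanishes at every $\Qpbar$-point $z$ of $R^\square_{Q_m}$.

Let $\Pi$ be the automorphic representation attached to $z$ by Proposition~\ref{prop:aut}(2). By \cite{Car1,Car2}, $\Pi$ is tempered at every finite place and satisfies local-global compatibility there, including at the places above $p$. We choose members of its local packets as follows.
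\begin{itemize}
\item At $v$, choose $\pi_v$ as in Lemma~\ref{lem:packet}. It contains $\sigma$, and $f$ acts on it by $z(\eta(f))$.
\item At the other finite places $w\notin Q_m$, choose $\pi_w$ with $\pi_w^{U_w}\ne0$.
\item At $u\in Q_m$, the parameter is a sum of distinct unitary characters. We take for $\pi_u$ the corresponding principal series, which is irreducible.
\end{itemize}

In the last case, every Weyl conjugate of the inducing character occurs in the Jacquet module. By Jacquet's lemma, $\pi_u^{U_u}$ therefore contains a vector on which $[U_utU_u]$ acts, for all dominant $t\in T(L_u)$, by
\[
\prod_{i=1}^nz\bigl(\psi_{u,i}(\Art t_i)\bigr)\,|t_i|^{i-1}.
\]
So $\Delta_u$ acts on this vector through $z$. For $t=\lambda(\varpi_u)$ the eigenvalue reduces to $\lambda(\overline t)$, because $\mathbf Nu\equiv1\bmod p$.

By Theorem~\ref{thm:arthur}, these local representations make up an automorphic representation of $\mathbf G$ of weight $\bigotimes_{w\in S}\pi_\alg(r_w)$. On the other hand, $\Hom_\cO(M_m(\sigma^\circ),\Qpbar)$ is the part with residual eigenvalues $\lambda(\overline t)$ of the space of algebraic automorphic forms of this weight, of level $U^v(m)$, and of type $\sigma$ at $v$. It therefore contains a nonzero vector on which $\Delta_m$ acts through $z$ and $f$ acts by $z(\eta(f))$. So $z(\eta(f))$ is a root of $(z\circ j_m)(P_m)$, as required.
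\end{proof}

\section{The Breuil--Schneider conjecture}\label{sec:BS}

Let $\fZ$ be the Bernstein centre of $G(F)$, and let $\chi_r$ be the character by which it acts on $\pi_\sm(r)$. For an irreducible representation $\sigma$ of $K$ occurring in $\pi_\sm(r)$, put
\[
\pi(r,\sigma)=\bigl(\cInd_K^{G(F)}\sigma\bigr)\otimes_{\fZ,\chi_r}E .
\]
This representation has finite length, and all its irreducible subquotients occur in $\pi_\sm(r)$.

\begin{thm}\label{thm:main}
Let $G$ be $\Sp_{2n}$ or $\SO_{2n+1}$, suppose that $p\nmid 2N$, and let $r$ be a potentially crystalline parameter of regular weight. Then for every $\sigma$ as above, $\pi(r,\sigma)\otimes\pi_\alg(r)$ admits a nonzero unitary admissible Banach completion.
\end{thm}

\begin{proof}
Let $V$ be the representation of \S\ref{ss:banach}, and let $X$ be the space of smooth vectors in $\Hom_E(\pi_\alg(r),V)$. As $\pi_\alg(r)$ is absolutely irreducible over the Lie algebra, the evaluation map $X\otimes\pi_\alg(r)\to V$ is injective.

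The space $\Hom_K(\sigma,X)=\Hom_K(\sigma\otimes\pi_\alg(r),V)$ is a finite-dimensional $\fZ$-module. Let $\Sigma$ be the finite set of $\Qpbar$-points of $\Omega$ in its support. Suppose that $\chi_r\notin\Sigma$. Since $\iota$ is injective, some $f\in\fZ'$ vanishes on $\iota(\Sigma)$ but not at $\phi_r$. This $f$ acts nilpotently on $\Hom_K(\sigma,X)$, which contradicts Theorem~\ref{thm:lg}.

So $\Hom_K(\sigma,X)$ contains an eigenvector with character $\chi_r$. Frobenius reciprocity gives a nonzero map $\pi(r,\sigma)\to X$, and hence a nonzero map $\pi(r,\sigma)\otimes\pi_\alg(r)\to V$. The closure of its image is unitary and admissible, since $V$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
For $G=\GL_N$, combine Theorem~\ref{thm:PD} with \cite[Corollary 5.4]{CEG}, which gives the conclusion for generic potentially diagonalisable $r$ of regular weight when $p\nmid2N$.

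For the other groups, choose any $\sigma$. The image of $\pi(r,\sigma)$ in $X$ is nonzero and has finite length, so it contains an irreducible subrepresentation. This must be $\pi_\sm(r)$. Thus $\BS(r)$ embeds in $V$, and we take its closure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If $r$ is crystalline, then $\phi_0$ is zero or the trivial character, and $\pi_\sm(r)$ is an unramified principal series. Apply Theorem~\ref{thm:main} with $\sigma=\mathbf 1$, noting that $\fZ$ surjects onto $\mathcal H$.
\end{proof}

\appendix

\section{Potential diagonalisability}\label{app}

Recall from \cite[\S1.4]{BLGGT} that two crystalline lattices \emph{connect} if they have the same reduction and the same Hodge--Tate weights, and lie on a common irreducible component of the crystalline lifting ring. A representation is \emph{potentially diagonalisable} if, over some finite extension, it connects to a sum of crystalline characters. This does not depend on the lattice \cite[Lemma 1.4.1]{BLGGT}.

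\begin{thm}\label{thm:PD}
Let $p$ be odd. Every potentially crystalline representation $\rho:G_F\to\GL_N(\Qpbar)$ is potentially diagonalisable.
\end{thm}

Following Kisin's use of local models \cite{Kis09}, we join the Breuil--Kisin module of $\rho$ to a diagonal one. The connecting family need not be crystalline. We correct it, over a larger field, using the density of $\Qpbar$ in $B_\dR^+$.

\subsection{Period matrices}
Let $C$ be the completion of $\overline F$, let $F_0$ be the maximal unramified subfield of $F$, and put $B=B_{\max}^+$. We use two facts, valid for each $a\ge1$.
\begin{itemize}
\item The sequence of Banach spaces $0\to\Qp t^a\to B^{\varphi=p^a}\to B_\dR^+/t^a\to0$ is exact \cite[\S III.3]{Col98}.
\item $\overline F$ is dense in $B_\dR^+/t^a$ \cite{Col12}.
\end{itemize}
For a reduced affinoid $E$-algebra $A$, put $B_A=B\hot_{\Qp}A$ and $B^+_{\dR,A}=\varprojlim_a(B_\dR^+/t^a)\hot_{\Qp}A$. The exact sequence has a continuous linear splitting, and stays exact after applying $\hot A$. In particular,
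\begin{equation}\label{eq:fund}
\text{an element of }B_A[1/t]^{\varphi=1}\text{ whose image lies in }B^+_{\dR,A}\text{ belongs to }A .
\end{equation}

Fix $\mu=(\mu_\kappa)_{\kappa:F\to E}$, where each $\mu_\kappa\in\Z^N$ is dominant with entries in $[0,h]$. For an element $x$ of an algebra over $F\otimes_{\Qp}E=\prod_\kappa E$, let $x^\mu$ be the diagonal matrix with $\kappa$-component $\diag(x^{\mu_{\kappa,i}})$.

A \emph{period matrix} over $A$ is a matrix $Y\in\GL_N(B_A[1/t])$ such that
\[
\varphi(Y)=Yb,\qquad Y=g_1t^\mu g
\]
for some $b\in\GL_N(F_0\otimes A)$ and $g_1,g\in\GL_N(B^+_{\dR,A})$. We call $Y$ \emph{algebraic} if $g$ can be chosen with entries in $F'\otimes_{\Qp}A$, for some finite extension $F'/F$.

In that case, for $\gamma\in G_{F'}$ the matrix $\gamma(Y)Y^{-1}$ is fixed by $\varphi$ and equals $\gamma(g_1)\varepsilon(\gamma)^\mu g_1^{-1}$. By \eqref{eq:fund}, the formula $\rho_Y(\gamma)=Y\gamma(Y)^{-1}$ defines a continuous representation $\rho_Y:G_{F'}\to\GL_N(A)$. The columns of $Y$ are invariant vectors, and the columns of $Yg^{-1}=g_1t^\mu$ are adapted to the filtration. So every specialisation of $\rho_Y$ is crystalline with Hodge--Tate weights $\mu$.

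\begin{lem}\label{lem:perturb}
Let $Y=g_1t^\mu g$ be a period matrix over $A$. If $g'\in M_N(B^+_{\dR,A})$ is close enough to $g$ modulo $t^{h+1}$, then there is a period matrix $Y'=g_1't^\mu g'$ such that $Y'Y^{-1}$ is fixed by $\varphi$.
\end{lem}

\begin{proof}
Put $M=M_N(B^+_{\dR,A})$, $J=g_1t^\mu$ and $\delta=gg'^{-1}-1$. Let $\mathcal Q$ be the Banach space $M/Mt^\mu=M/MJ$. For $x\in\mathcal Q$, the element $xJ^{-1}$ is well defined in $t^{-h}M/M$. Using the continuous splitting, lift it to a matrix $z(x)$ with entries in $t^{-h}B_A^{\varphi=p^h}$. Then $\ell(x):=z(x)J$ lies in $M$ and lifts $x$. The map $\ell$ is linear, and is continuous modulo $t^{h+1}$.

Consider the equation
\[
x+\ell(x)\delta+J\delta=0\quad\text{in }\mathcal Q .
\]
If $\delta$ is small modulo $t^{h+1}$, then $x\mapsto\ell(x)\delta$ has norm less than $1$. So there is a solution $x$, and it tends to $0$ with $\delta$. Put $Z=1+z(x)$. The equation says that
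\[
ZYg'^{-1}=(J+\ell(x))(1+\delta)=g_1't^\mu
\]
for some $g_1'\in M$. As $(g_1'-g_1)t^\mu$ is small modulo $t^{h+1}$, the matrix $g_1'$ is close to $g_1$ modulo $t$, and hence is invertible.

It follows that $\det Z$ is a unit of $B^+_{\dR,A}$. By \eqref{eq:fund} it lies in $A$, and it vanishes at no point, so it lies in $A^\times$. Thus $Y'=ZY$ is a period matrix of the required form.
\end{proof}

\begin{prop}\label{prop:connect}
Let $Y$ be a period matrix over an affinoid algebra $A$ which is a domain. Suppose that its specialisations at two $E$-points $x_0,x_1$ are algebraic. Then, over a finite extension of $F$, the representations $\rho_{Y(x_0)}$ and $\rho_{Y(x_1)}$ have lattices which connect.
\end{prop}

\begin{proof}
We may assume that $x_0\ne x_1$. Choose $f_0,f_1\in A$ with $f_0+f_1=1$ and $f_i(x_j)=\delta_{ij}$. Write $Y=g_1t^\mu g$, and let $g^{(i)}$ be an algebraic choice of the factor $g$ for $Y(x_i)$.

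We first arrange that $g(x_i)=g^{(i)}$. The factor $g$ is unique up to left multiplication by a unit of the ring $\{a\in M:t^\mu at^{-\mu}\in M\}$. Define the \emph{Levi part} of $a$ to be its block diagonal part modulo $t$, the blocks being given by the equal entries of $\mu$. An element of this ring is a unit exactly when its Levi part is invertible.

Write $g^{(i)}=a_ig(x_i)$. We may multiply $g^{(i)}$ on the left by any invertible block diagonal matrix over $\overline F\otimes E$. Since $\overline F$ is dense in $C$, we can thus make the Levi part of $a_i$ as close to $1$ as we wish. Then $a=f_0a_0+f_1a_1$ is a unit, and we replace $g$ by $ag$.

Next choose $g''\in M_N(\overline F\otimes A)$ very close to $g$ modulo $t^{h+1}$, and put
\[
g'=g''+\sum_if_i\cdot\bigl(g^{(i)}-g''(x_i)\bigr).
\]
This is again close to $g$, and it agrees with $g$ at $x_0$ and $x_1$. Lemma~\ref{lem:perturb} gives an algebraic period matrix $Y'$. By \eqref{eq:fund} we have $Y'(x_i)Y(x_i)^{-1}\in\GL_N(E)$. So $\rho_{Y'}$ specialises at $x_i$ to a conjugate of $\rho_{Y(x_i)}$.

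By continuity, some open subgroup $G_{F''}$ is mapped by $\rho_{Y'}$ into $1+pM_N(A^\circ)$, where $A^\circ$ is the ring of power-bounded elements. This gives a map to $A$ from the lifting ring of the trivial representation of $G_{F''}$. As $A$ is reduced and all its points are crystalline of weight $\mu$, the map factors through the crystalline lifting ring. As $A$ is a domain, it factors through one irreducible component.
\end{proof}

\subsection{Breuil--Kisin modules}
Let $k_F$ be the residue field of $F$. Let $\cE(u)\in W(k_F)[u]$ be the Eisenstein polynomial of a uniformiser $\varpi_F$, of degree $e$. We embed $W(k_F)[[u]]$ in $\Ainf$ by $u\mapsto[\varpi_F^\flat]$. Put $\fS_A=W(k_F)[[u]]\hot_{\Z_p}A^\circ$, where the completion is $p$-adic and $\varphi$ acts trivially on $A^\circ$. Let $A^{\circ\circ}$ be the ideal of topologically nilpotent elements of $A^\circ$; it is nilpotent modulo $p$.

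We say that $X\in M_N(\fS_A)$ is \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(a)] $\cE^hX^{-1}\in M_N(\fS_A)$.
\item[(b)] $X=g_1\cE^\mu g$, with $g_1,g$ invertible over the $\cE$-adic completion $(F\otimes A)[[\cE]]$ of $\fS_A[1/p]$.
\item[(c)] $X\equiv P^{-1}\varphi(P)\bmod A^{\circ\circ}$ for some $P\in\GL_N(C^\flat\otimes_{\F_p}A^\circ/A^{\circ\circ})$.
\end{enumerate}

\begin{lem}\label{lem:period}
A good matrix $X$ determines a period matrix $Y_X$, up to left multiplication by $\GL_N(A^\circ)$ and compatibly with specialisation. If $A=E$ and $X$ is diagonal, then $Y_X$ is algebraic and $\rho_{Y_X}$ is a sum of characters.
\end{lem}

\begin{proof}
The map $\varphi-1$ is surjective on $C^\flat$. So we can lift $P$ successively modulo the powers of $A^{\circ\circ}$ to a matrix $Y_0\in\GL_N(W(C^\flat)\hot A^\circ)$ with $\varphi(Y_0)=Y_0X$. It is unique up to $\GL_N(A^\circ)$.

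Suppose that a vector $x$ over $W(C^\flat)\hot A^\circ$ satisfies $\varphi(x)=xX'$, where $X'$ has entries in $\Ainf\hot A^\circ$. Then $x$ also has entries in $\Ainf\hot A^\circ$. Otherwise, dividing its class by a power of $p$ would give a nonzero solution over $(C^\flat/\cO_{C^\flat})\otimes A^\circ/p$. This is impossible, because $\varphi$ multiplies the order of a pole by $p$, while $X'$ does not increase it.

Choose $\mathfrak t\in\Ainf$ with $\varphi(\mathfrak t)=\cE\mathfrak t$, such that $\varphi(\mathfrak t)$ is a unit multiple of $[\epsilon]-1$. Then $\mathfrak t$ is a unit in $B_\dR^+$, and $\varphi(\mathfrak t)$ divides $t$ in $B$. By (a), the previous paragraph applies to the rows of $Y_0$ and to the columns of $\mathfrak t^hY_0^{-1}$. Hence
\[
Y_0\in\GL_N(B^+_{\dR,A}),\qquad\varphi(Y_0)\in\GL_N(B_A[1/t]).
\]

Put $b=\varphi(X)|_{u=0}$ and
\[
\Xi_i=b\,\varphi(b)\cdots\varphi^{i-1}(b)\;\varphi^i(X)^{-1}\cdots\varphi(X)^{-1}.
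\]
The element $\varphi(\cE)/p$ is a unit of $A_{\max}$. So each factor and its inverse has entries in $p^{-h}A_{\max}\hot A^\circ$. Moreover $\varphi^i(X)-\varphi^{i-1}(b)$ is divisible by $u^{p^i}\in p^{\lfloor p^i/e\rfloor}A_{\max}$. Thus the $\Xi_i$ and their inverses converge. The limit $\Xi\in\GL_N(B_A)$ satisfies $\Xi\varphi(X)=b\varphi(\Xi)$. We set
\[
Y_X=\varphi(Y_0)\Xi^{-1}=Y_0X\Xi^{-1}.
\]
The first expression gives $\varphi(Y_X)=Y_Xb$. The second gives the required factorisation, by (b) and because $\cE/t$ is a unit of $B_\dR^+$.

If $A=E$ and $X$ is diagonal, then we may take $Y_X$ diagonal. Its factor $g$ may then be taken to be a permutation matrix in each $\kappa$-component.
\end{proof}

We recall the part of Kisin's theory that we need \cite[\S\S1.2, 2.1]{Kis06}, \cite[Theorem 1.2.1]{Kis10}. A crystalline lattice $\rho$ with weights $\mu$ has a Breuil--Kisin module, which is free over $\fS_E$ and whose \'etale realisation is the restriction of $\rho$ to the Galois group of $F(\varpi_F^{1/p^\infty})$. Its Frobenius matrix $X$ is good, and the columns of $Y_X$ form a basis of $D_{\mathrm{cris}}(\rho)$. Passing to a basis adapted to the Hodge filtration shows that $Y_X$ is algebraic, with $\rho_{Y_X}\cong\rho$.

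We also use the local model $M(\mu)$. It is the closure, in the affine Grassmannian over $\cO$ of lattices for the $\cE$-adic completion of $W(k_F)[u]$, of the orbit of $\cE^\mu$ in the generic fibre. It is normal \cite[Theorem 1.1]{Lev}. Its points are lattices $\mathcal L$ with $\cE^h\mathcal L_0\subset\mathcal L\subset\mathcal L_0$, where $\mathcal L_0$ is the standard lattice.

\begin{proof}[Proof of Theorem~\ref{thm:PD}]
After twisting and enlarging $F$, we may assume that $\rho$ is crystalline with weights $\mu$ in $[0,h]$, and that its reduction is trivial. Let $X_1$ be the Frobenius matrix of its Breuil--Kisin module.

\emph{Step 1: a diagonal matrix.}
We have $\overline X_1=P^{-1}\varphi(P)$, with $P$ invertible over $k_F((u))\otimes\F=\prod_{\tau:k_F\to\F}\F((u))$. By the Iwasawa decomposition, after a change of basis $P$ is upper triangular, with Laurent polynomial entries and with powers of $u$ on the diagonal. So $\overline X_1$ is an upper triangular polynomial matrix, whose $\tau$-component has diagonal $u^{a_\tau}$ for some $a_\tau\in\Z^N$.

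Put $\mu_\tau=\sum_{\kappa\mid\tau}\mu_\kappa$. By (b), each $i\times i$ minor of the $\tau$-component of $\overline X_1$ has $u$-adic valuation at least the sum of the $i$ smallest entries of $\mu_\tau$. By (a), equality holds for $i=N$. Applying this to the principal minors shows that $a_\tau$ lies in the convex hull of the permutations of $\mu_\tau$. So $a_\tau=\sum_{w\in S_N}c_{\tau,w}\,w\mu_\tau$, for rational numbers $c_{\tau,w}\ge0$ with sum $1$.

Let $d$ be a common denominator of the $c_{\tau,w}$. Replace $F$ by $F(\varpi_F^{1/d})$ and $X_1(u)$ by $X_1(u^d)$. With compatible choices of roots, this does not change the image of $X_1$ over $\Ainf$, so it does not change $Y_{X_1}$. It multiplies $a_\tau$ by $d$, and replaces each $\kappa$ by $d$ embeddings of the same weight. Assign the permutation $w$ to $dc_{\tau,w}$ of these. We may therefore assume that $a_\tau=\sum_{\kappa\mid\tau}w_\kappa\mu_\kappa$ for some $w_\kappa\in S_N$. Let $X_0$ be the diagonal matrix with $\tau$-component
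\[
\prod_{\kappa\mid\tau}(u-\kappa(\varpi_F))^{w_\kappa\mu_\kappa}.
\]
It is good, and $\overline X_0$ is the diagonal part of $\overline X_1$.

\emph{Step 2: a curve in characteristic $p$.}
Conjugate $\overline X_1$ and $P$ by $\diag(s^N,\dots,s)$, where $s$ is a variable fixed by $\varphi$. This gives matrices $\overline X(s)$ and $P(s)$ which are polynomial in $s$, and which satisfy
\[
\overline X(s)=P(s)^{-1}\varphi(P(s)),\qquad\overline X(1)=\overline X_1,\qquad\overline X(0)=\overline X_0 .
\]
Choose $c>h$ such that $\overline X_1$ and $X_0$ have degree less than $ce$ in $u$. By Weierstrass division, $X_1=X_1'+\cE^cX_1''$, where $X_1'$ has degree less than $ce$ and $X_1''\equiv0\bmod\varpi$.

Let $\cX$ be the $\cO$-scheme of pairs $(\mathcal L,X)$, where $\mathcal L\in M(\mu)$ and $X$ is a polynomial matrix of degree less than $ce$ whose columns generate $\mathcal L/\cE^c\mathcal L_0$. Since $\cE^c\mathcal L_0\subset\cE\mathcal L$, these columns form a basis of $\mathcal L$. The scheme $\cX$ is open in a vector bundle over $M(\mu)$, so it is normal.

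The matrices $X_0$ and $X_1'$ give $\cO$-points of $\cX$. The lattice spanned by $\overline X(s)$ lies in $M(\mu)$ for $s\ne0$, because $M(\mu)$ is stable under $\GL_N$. It also does so for $s=0$, because $M(\mu)$ is closed. So the graph of $s\mapsto\overline X(s)$ is a connected closed curve in the special fibre of $\cX\times\A^1$. Its tube contains the points $x_0=(X_0,0)$ and $x_1=(X_1',1)$. By normality and \cite[Theorem 7.4.1]{dJ}, this tube is a connected normal rigid space.

\emph{Step 3: a good family.}
The orbit of $\cE^\mu$ is smooth, and the orbit map has a section over each translate of the big cell. A general translate contains the lattices of both $X_0$ and $X_1'$. So there is a smooth affine open subscheme $U\subset\cX_E$, containing both points, over which the universal matrix $X$ satisfies (b).

The intersection of the tube with $(U\times\A^1)^{\mathrm{an}}$ is the complement of a proper closed analytic subset of the tube, so it is still connected. Let $\widetilde X(s)$ be a polynomial lift of $\overline X(s)$ of degree less than $ce$ in $u$. The intersection is contained in the subspace of $(U\times\A^1)^{\mathrm{an}}$ on which $|s|\le1$ and all coefficients of $X-\widetilde X(s)$ have absolute value less than $1$. That subspace is an increasing union of affinoids. So $x_0$ and $x_1$ lie in the same connected component $\operatorname{Sp}A$ of one of them. Being smooth and connected, $A$ is a domain.

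Consider
\[
\mathbf X=X+s\,\cE^cX_1''\in M_N(\fS_A).
\]
It specialises to $X_0$ at $x_0$ and to $X_1$ at $x_1$. It satisfies (b), as its columns are again a basis of $\mathcal L$. It satisfies (c), with the matrix $P(s)$.

To check (a), let $D$ be the monic polynomial with $\tau$-component $\prod_{\kappa\mid\tau}(u-\kappa(\varpi_F))^{\sum_i\mu_{\kappa,i}}$. By (b) and Weierstrass division, $D$ divides both $\det\mathbf X$ and $\cE^h\operatorname{adj}(\mathbf X)$ in $\fS_A$. The quotient $\det\mathbf X/D$ is congruent to $1$ modulo $A^{\circ\circ}$, so it is a unit. This proves (a), and $\mathbf X$ is good.

By Lemma~\ref{lem:period} and Kisin's theory, $Y_{\mathbf X}$ is a period matrix which is algebraic at $x_0$ and at $x_1$. It gives a sum of crystalline characters at $x_0$, and $\rho$ at $x_1$. Proposition~\ref{prop:connect} completes the proof.
\end{proof}

\end{document}
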